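# Weak units and infinite loop spaces: the homotopy types of strict higher groupoids without identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Thomason homotopy type of a strict $n$-category, $n\le\omega$, whose identities are freely adjoined and whose other cells admit weak units and weak inverses. We prove that its $2$-connected cover is an infinite loop space. Conversely, when only four levels of composition are required to be strict, every $2$-connected infinite loop space occurs. We deduce that the only simply connected finite complexes modelled by such groupoids are the contractible ones. We also determine which $2$-connected rational types and which $2$-connected $5$-types are modelled.

**Contents.** Introduction. 1. Classifying spaces and path spaces. 2. Non-unital groupoids. 3. An abstract Eckmann–Hilton theorem. 4. The stability theorem. 5. Permutative models of infinite loop spaces. 6. The converse of the stability theorem. 7. Realizable homotopy types.

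## Introduction

There are two ways of asking strict higher categories to describe homotopy types. The first goes back to Grothendieck's nerve and to Thomason's model structure on $\mathcal{C}at$ [Th]. One attaches a classifying space $NX$ to every strict $n$-category $X$ and inverts the $n$-functors that induce weak equivalences. Ara and Maltsiniotis [AM1] reduced the existence of a corresponding model structure to two conditions, which they verified for $n=2$. Gagna [Ga] proved that the homotopy category so obtained is always that of spaces, and a recent preprint [Op] constructs the model structure for all $n\le\omega$.

The second way is more demanding. One wants the categories of arrows of $X$ to describe the path spaces of $NX$, at every level, so that homotopy groups can be read on the cells. Strict $\omega$-groupoids have this property, but the Eckmann–Hilton argument makes them abelian: the simply connected ones give only products of Eilenberg–Mac Lane spaces [BH, Ar]. Kapranov and Voevodsky [KV] proposed weakening the inverses. Simpson [Si] showed that this is not enough, and conjectured that it suffices to weaken the units as well.

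Kock gave one formulation of this conjecture [Ko1], and showed that a form of commutativity survives the removal of units in the doubly degenerate case [Ko2]. Joyal and Kock [JK] obtained all simply connected $3$-types. Henry [He2] distinguished a *regular* form, in which only the compositions of ball-shaped diagrams are strict, from a *general* form, in which all compositions and whiskerings are. He proved the first and left the second open. Chanavat and Hadzihasanovic [CH] have since developed the regular approach for $(\infty,n)$-categories.

This article concerns the structures of the general form, which we call *non-unital $n$-groupoids*. We ask what replaces the Eckmann–Hilton theorem for them. The answer is that strict commutativity becomes commutativity up to all higher homotopies.

**Theorem A.** *If $X$ is a non-unital $n$-groupoid, $n\le\omega$, then the $2$-connected cover of every component of $NX$ is an infinite loop space.*

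The proof uses only the four compositions $*_0,\dots,*_3$. It therefore applies to *simplicial* non-unital $4$-groupoids, in which the $4$-cells form spaces. In this generality the conclusion is exact.

**Theorem B.** *A $2$-connected space has the weak homotopy type of a simplicial non-unital $4$-groupoid if and only if it is an infinite loop space.*

Call a space *realizable* if it is weakly equivalent to $NX$ for an ordinary non-unital $n$-groupoid $X$ and some $n\le\omega$.

**Theorem C.**

*(a) A connected finite complex with finite fundamental group is realizable if and only if it is contractible.*

*(b) A $2$-connected rational space is realizable if and only if it is a product of Eilenberg–Mac Lane spaces.*

*(c) A $2$-connected $5$-type is realizable if and only if it is an infinite loop space.*

In particular no sphere of dimension at least $2$ is realizable, nor is any non-trivial simply connected compact Lie group. The obstruction is thus finer than the vanishing of Whitehead products, which holds in every Lie group.

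The idea of the proof of Theorem A is as follows. Choose a $1$-cell $f:x\to x$ and a $2$-cell $e:f\Rightarrow f$. The $1$-cell $f^m$ has $m$ columns, and each set $F$ of columns gives a $2$-cell $e_F$. A $3$-cell lying over $e_F$ may tie several columns together. Two cells of this kind on disjoint sets of columns need not commute, as in Forest's example of two crossing $3$-cells [Fo, 1.3.9], which suggested our construction. However, higher cells whose $3$-dimensional boundaries split into columns do commute strictly, however the columns are interlaced. In a groupoid these cells carry all the homotopy above dimension $2$, and they can be assembled into a $\Gamma$-space.

The argument uses whiskering, and we make no claim about Kock's fair categories, which have none. We also leave open whether every $2$-connected infinite loop space is realizable by an ordinary $\omega$-groupoid.

**Organization of the article.** Section 1 recalls classifying spaces and a delooping lemma, and Section 2 introduces non-unital groupoids. Section 3 is the abstract part of the article: it produces an infinite loop space from a system of commuting monoids. In Section 4 we find such a system in every non-unital groupoid and deduce Theorem A. Sections 5 and 6 prove the converse half of Theorem B. The last section contains the applications.

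**Notation and terminology.** A space is a simplicial set or a compactly generated topological space, and we pass from one to the other by realization and singular complex. We write $\mathrm{Path}_T(x,y)$ for the space of paths from $x$ to $y$ in $T$, and $|Z|$ for the diagonal of a bisimplicial set $Z$. Homotopy colimits are those of Bousfield and Kan. An infinite loop space is a space weakly equivalent to the zeroth space of an $\Omega$-spectrum. All $n$-categories are strict. Composition along $j$-cells is written $*_j$, in diagrammatic order. In a composite, a cell of lower dimension stands for its iterated identity.

## 1. Classifying spaces and path spaces

**1.1.** For $n$ finite, a *simplicial $n$-category* is a simplicial object in $n$-categories that is constant on cells of dimension $<n$. For $n=0$ this is a simplicial set. For $n>0$ it is a category enriched in simplicial $(n-1)$-categories. Ordinary $n$-categories are the constant ones. When $n=\omega$ we consider only ordinary $\omega$-categories.

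Set $NX=X$ for $n=0$, and inductively
$$NX=\Big|\,q\mapsto\coprod_{x_0,\dots,x_q}NX(x_0,x_1)\times\dots\times NX(x_{q-1},x_q)\Big| .$$
For $n=\omega$, let $NX$ be the union of the classifying spaces of the underlying $k$-categories of $X$. It satisfies the same formula.

The functor $N$ preserves sums and finite products. For ordinary $X$ it is the diagonal of the multisimplicial nerve, and it is naturally weakly equivalent to the Street nerve [AM2]. A morphism is a *Thomason equivalence* if its image under $N$ is a weak equivalence. We write $\pi_0X$ for $\pi_0NX$.

**1.2.** A *Segal category* is a simplicial space $Z$ with $Z_0$ discrete, so that $Z_q=\coprod Z(x_0,\dots,x_q)$, such that the maps $Z(x_0,\dots,x_q)\to\prod_i Z(x_{i-1},x_i)$ are weak equivalences. An *arrow* is a vertex of some $Z(x,y)$. There are canonical maps $Z(x,y)\to\mathrm{Path}_{|Z|}(x,y)$. Every Segal category is connected by degreewise weak equivalences to the nerve of a simplicial category with the same objects [DKS].

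The next lemma is the usual telescope argument for group completion [MS].

**Lemma 1.3.** *Let $Z$ be a Segal category and $y_0\to y_1\to\cdots$ a sequence of arrows. Write $Z(x,y_\infty)$ for the telescope of the $Z(x,y_k)$. Suppose that every arrow $x\to x'$ induces a weak equivalence $Z(x',y_\infty)\to Z(x,y_\infty)$. Then, for every $x$, the canonical maps induce a weak equivalence*
$$Z(x,y_\infty)\longrightarrow\operatorname{hocolim}_k\mathrm{Path}_{|Z|}(x,y_k)\simeq\mathrm{Path}_{|Z|}(x,y_0).$$

*Proof.* We may assume that $Z$ is a simplicial category. If all arrows act by weak equivalences on a simplicial presheaf $\Phi$, then $\Phi(x)$ is the homotopy fibre at $x$ of $\operatorname{hocolim}\Phi\to|Z|$ [Se, Proposition 1.6]. Apply this to $\Phi=Z(-,y_\infty)$. The homotopy colimit of the representable presheaf $Z(-,y_k)$ contracts onto the identity of $y_k$. This contraction identifies its homotopy fibre at $x$ with $\mathrm{Path}_{|Z|}(x,y_k)$, and the inclusion of $Z(x,y_k)$ with the canonical map. Pass to the telescope. ∎

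## 2. Non-unital groupoids

**2.1.** Call a cell *proper* if it is not an identity. In particular objects are proper. An $n$-category is *non-unital* if:

- the source and the target of a proper cell are proper;
- a composite of two $k$-cells is proper as soon as one of them is.

Morphisms are required to preserve proper cells. These are the $n$-categories obtained by freely adjoining identities to a globular set with strict compositions and whiskerings. For $n=\omega$ they are the non-unital $\infty$-categories of [He1, He2]. A *simplicial non-unital $n$-category* is a simplicial object in non-unital $n$-categories that is constant in dimensions $<n$. Unless we say "ordinary", both kinds are allowed.

Let $X$ be non-unital of dimension $n\ge1$, and let $X^\circ(x,y)$ be the full subcategory of $X(x,y)$ on the proper $1$-cells. It is a non-unital $(n-1)$-category, called a *proper hom* of $X$. We have
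$$X(x,x)=X^\circ(x,x)\amalg\{1_x\},\qquad X(x,y)=X^\circ(x,y)\quad\text{for }x\ne y.$$
Iterating gives the proper homs *of depth $j$*, whose objects are proper $j$-cells. The proper hom of depth $0$ is $X$ itself.

**Definition 2.2.** A non-unital $n$-category $X$ is a *non-unital $n$-groupoid* if every iterated proper hom $Y$ of $X$ of positive dimension, including $X$, satisfies:

- (G1) every object of $Y$ has a proper endomorphism;
- (G2) for every proper $1$-cell $u:y\to z$ of $Y$ and every object $t$, the whiskering morphisms $Y^\circ(z,t)\to Y^\circ(y,t)$ and $Y^\circ(t,y)\to Y^\circ(t,z)$ are Thomason equivalences.

When $Y$ is a simplicial $1$-category, $u$ ranges over vertices.

**Proposition 2.3.** *Let $X$ be a non-unital $n$-groupoid, $n\ge1$. For all objects $x,y$, the map $NX^\circ(x,y)\to\mathrm{Path}_{NX}(x,y)$ is a weak equivalence. Consequently, a morphism of non-unital $n$-groupoids is a Thomason equivalence if and only if it is surjective on $\pi_0$ and induces Thomason equivalences on proper homs.*

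*Proof.* Apply Lemma 1.3 to the sequence $y\to y\to\cdots$ given by a proper endomorphism. The transition maps land in $NX^\circ(x,y)$ and are weak equivalences there. So this space is equivalent to the telescope, and the hypothesis of the lemma follows from (G2). ∎

In particular, the classifying space of an ordinary non-unital $n$-groupoid is an $n$-type, and its homotopy groups are the $\pi_0$ of its iterated proper homs.

Definition 2.2 covers the formulation in terms of cells. Call a morphism an *algebraic equivalence* if it induces a bijection on the $\pi_0$ of all iterated proper homs, including that of depth $0$.

**Proposition 2.4.** *Let $X$ be an ordinary non-unital $n$-category, $n\le\omega$. Suppose that in every iterated proper hom of positive dimension:*

*(a) each object $y$ has a proper endomorphism $\epsilon_y$, whiskering by which, on either side, is an algebraic equivalence;*

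*(b) for each proper $u:y\to z$ there is a proper $v:z\to y$ such that $uv$ and $vu$ lie in the components of $\epsilon_y$ and $\epsilon_z$.*

*Then $X$ is a non-unital $n$-groupoid.*

*Proof.* For $n$ finite, argue by induction. The proper homs of $X$ are groupoids, so algebraic equivalences between them are Thomason equivalences, by Proposition 2.3 applied repeatedly. Whiskerings by $1$-cells of the same component induce homotopic maps. So (a) and (b) give (G2).

Let $n=\omega$, and let $\tau_k$ be the truncation that identifies $k$-cells joined by a zigzag. Each $\tau_kX$ satisfies the hypotheses, hence is a groupoid. For every $Y$, the map $NY\to N\tau_kY$ is $(k+1)$-connected. This is clear for $k=0$, and the formula of 1.1 raises connectivity by one because the map is bijective in degree $q=0$. The whiskering morphisms of $X$ become Thomason equivalences after every truncation, so they are Thomason equivalences. ∎

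**Example 2.5.** A strict $\omega$-groupoid gives a non-unital one: declare all its cells proper and adjoin new identities. The homotopy groups do not change. Starting from a group, we obtain every connected aspherical space. Starting from a chain complex with zero differential, we obtain every product of abelian Eilenberg–Mac Lane spaces, the splitting being given by the projections to the individual degrees.

## 3. An abstract Eckmann–Hilton theorem

Write $[m]=\{1,\dots,m\}$. For $F\subset[m]$ and $F'\subset[m']$, put $F\boxtimes F'=F\cup(m+F')\subset[m+m']$.

**Definition 3.1.** A *commuting system* consists of simplicial monoids $G_m(F)$, for $m\ge0$ and $F\subset[m]$, with $G_m(\varnothing)$ trivial, and of homomorphisms
$$w_{L,R}:G_m(F)\to G_m(L\cup F\cup R),\qquad\boxtimes:G_m(F)\times G_{m'}(F')\to G_{m+m'}(F\boxtimes F'),$$
the first for pairwise disjoint $L,F,R$. They are subject to three conditions.

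- (CS1) We have $w_{\varnothing,\varnothing}=\mathrm{id}$ and $w_{L',R'}w_{L,R}=w_{L\cup L',R\cup R'}$. The product $\boxtimes$ is associative, with unit $G_0(\varnothing)$, and
$$w_{L,R}(a)\boxtimes w_{L',R'}(a')=w_{L\boxtimes L',R\boxtimes R'}(a\boxtimes a').$$
- (CS2) If $F\cap F'=\varnothing$, any two homomorphisms $w_{L,R}:G_m(F)\to G_m(D)$ and $w_{L',R'}:G_m(F')\to G_m(D)$ with the same target have commuting images.
- (CS3) If $F\neq\varnothing$, the homomorphisms $w_{L,R}$, $1\boxtimes-$ and $-\boxtimes1$ with source $G_m(F)$ induce weak equivalences of classifying spaces. Here $1$ is the element of $G_1(\varnothing)$.

Fix such a system and put $A_m(F)=BG_m(F)$. This simplicial set has one vertex. For a finite set $F$ of positive integers, let $A_\infty(F)$ be the colimit of the $A_m(F)$ along $-\boxtimes1$. Since $B$ preserves products, a homomorphism between products of the monoids $G_m(F)$ induces a map between the corresponding products of the $A_m(F)$. We describe such maps by their formulas on the monoids.

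**3.2.** Let $C_m$ be the following simplicial category. Its objects are the sets $E$ of *even* elements of $[2m]$. The space of arrows $E\to E'$ is $A_{2m}(E'\smallsetminus E)$ if $E\subset E'$, and is empty otherwise. Composition is induced by
$$G_{2m}(F)\times G_{2m}(F')\to G_{2m}(F\cup F'),\qquad(a,b)\mapsto w_{\varnothing,F'}(a)\,w_{F,\varnothing}(b).$$
This is a homomorphism by (CS2), and it is associative by (CS1). The product $\boxtimes$ makes the spaces $V_m=NC_m$ into a graded simplicial monoid $V$.

For any graded simplicial monoid $U=(U_m)_{m\ge0}$, let $H(U)$ be the classifying space of the simplicial category whose objects are $0,1,2,\dots$ and whose arrows $i\to j$ form $U_{j-i}$, for $i\le j$. Given a vertex $u$ of $U_1$, let $U_\infty$ be the colimit of the $U_m$ under right multiplication by $u$. In all our examples, $u$ is the vertex at which all the subsets involved are empty.

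**Theorem 3.3 (Abstract Eckmann–Hilton theorem).** *The space $H(V)$ is an infinite loop space. Moreover, $H(V)$ and $V_\infty$ are connected, and the canonical maps*
$$V_\infty\to\Omega H(V),\qquad A_\infty(E)\to\mathrm{Path}_{V_\infty}(\varnothing,E)\quad(E\neq\varnothing)$$
*are weak equivalences.*

The rest of this section is devoted to the proof. We build a $\Gamma$-space on the odd integers, and then compare it with $V$ by using both parities at once.

**Lemma 3.4.** *Suppose that every $U_m$ is connected and that left multiplication by $u$ is a weak equivalence of $U_\infty$. Then $H(U)$ is connected and there is a natural weak equivalence $U_\infty\simeq\Omega H(U)$.*

*Proof.* Apply Lemma 1.3 to the sequence $0\to1\to\cdots$ given by $u$. At every object the telescope is equivalent to $U_\infty$. An arrow acts by left multiplication by a vertex of some $U_m$, and this is homotopic to left multiplication by $u^m$. ∎

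**3.5.** Let $S$ be a finite set and $m\le\infty$. Let $P_m(S)$ be the set of families $F=(F_s)_{s\in S}$ of pairwise disjoint finite sets of *odd* elements of $[2m]$, ordered by inclusion. For a family $D=(D_s)_{s\in S}$ of finite sets of even elements of $[2m]$, put
$$M_m(S;D)=\operatorname*{hocolim}_{F\in P_m(S)}\ \prod_{s\in S}A_{2m}(F_s\cup D_s),$$
the transition maps being the $w_{\varnothing,R}$. This space is connected, and $M_\infty(S;D)$ is the colimit of the $M_m(S;D)$.

**Lemma 3.6.** *Let $F\in P_\infty(S)$ be such that every $F_s\cup D_s$ is non-empty. Then the inclusion*
$$\prod_sA_\infty(F_s\cup D_s)\to M_\infty(S;D)$$
*is a weak equivalence.*

*Proof.* Let $P^+\subset P_\infty(S)$ consist of the families of non-empty sets. For $F^0\in P_\infty(S)$, we claim that the poset $Q=\{F'\in P^+:F'\ge F^0\}$ is weakly contractible.

Given a finite subposet $Q_0\subset Q$, choose distinct odd integers $\nu_s$ occurring neither in $F^0$ nor in any member of $Q_0$. The inequalities
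$$(F'_s)_s\le(F'_s\cup\{\nu_s\})_s\ge(F^0_s\cup\{\nu_s\})_s$$
show that $Q_0\to Q$ is null-homotopic. Since $Q$ is non-empty, the claim follows.

Thus $P^+$ is weakly contractible and homotopy cofinal. By (CS3), all transition maps over $P^+$ are weak equivalences. This proves the lemma for $F\in P^+$. In general, choose $F'\ge F$ in $P^+$ and use (CS3) again. ∎

**3.7.** Write $M_m(S)$ when all the $D_s$ are empty. A pointed map $\alpha:S_+\to T_+$ induces a map $M_m(S)\to M_m(T)$ by the formulas
$$F'_t=\bigcup_{\alpha(s)=t}F_s,\qquad a'_t=\prod_{\alpha(s)=t}w_{\varnothing,\,F'_t\smallsetminus F_s}(a_s).$$
By (CS2), the product does not depend on the order of its factors and defines a homomorphism. By (CS1), it is natural in $F$ and functorial in $\alpha$.

The isomorphisms $P_m(S)\times P_{m'}(S)\cong P_{m+m'}(S)$ and the product $\boxtimes$ make $M(S)=(M_m(S))_m$ a graded simplicial monoid, functorially in $S_+$. This use of homotopy colimits is modelled on the $\Gamma$-space of a commutative $\mathcal I$-monoid [Sc].

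Evaluate $M_m$ on the simplicial circle, whose set of $q$-simplices is $[q]_+$, and put $W_m=|q\mapsto M_m([q])|$. This gives a graded simplicial monoid $W$.

**Proposition 3.8.** *The space $H(W)$ is an infinite loop space.*

*Proof.* By Lemma 3.6, the projections give a weak equivalence $M_\infty(S)\to M_\infty([1])^S$. Left multiplication by $u$ shifts the sets $F_s$ by $2$, and acts on each $A_\infty(F_s)$ by $1\boxtimes1\boxtimes-$. It is a weak equivalence by Lemma 3.6 and (CS3).

Lemma 3.4 now shows that $H(M(S))\to H(M([1]))^S$ is a weak equivalence for every finite $S$, including $S=\varnothing$. So $S_+\mapsto H(M(S))$ is a $\Gamma$-space in the sense of Segal. The realization of such a functor on the simplicial circle is an infinite loop space [Se, §1]. Here this realization is $H(W)$. ∎

**3.9.** For $m\le\infty$, define a simplicial space $Z_m$ by
$$(Z_m)_q=\coprod_{E_0\subset\dots\subset E_q}M_m\big([q];(E_i\smallsetminus E_{i-1})_i\big),$$
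where the $E_i$ are finite sets of even elements of $[2m]$.

Let $\theta:\{0,\dots,r\}\to\{0,\dots,q\}$ be monotone, and put $I_j=\{i:\theta(j-1)<i\le\theta(j)\}$. The action of $\theta$ is given by
$$E'_j=E_{\theta(j)},\qquad F'_j=\bigcup_{i\in I_j}F_i,\qquad a'_j=\prod_{i\in I_j}w_{L_i,R_i}(a_i).$$
Here $L_i=E_{i-1}\smallsetminus E_{\theta(j-1)}$, and $R_i$ is determined by requiring the target to be $G_{2m}(F'_j\cup(E'_j\smallsetminus E'_{j-1}))$.

The factors commute by (CS2). The formula is natural in $F$ because $L_i$ does not depend on $F$. It is functorial in $\theta$ because of (CS1) and the equality
$$(E_c\smallsetminus E_b)\cup(E_b\smallsetminus E_a)=E_c\smallsetminus E_a\qquad(a\le b\le c).$$
By (CS1) again, $\boxtimes$ makes the spaces $\overline Z_m=|Z_m|$ into a graded simplicial monoid $\overline Z$.

The part of $Z_m$ where all the $F_i$ are empty is the nerve of $C_m$. The part where all the $E_i$ are empty is $q\mapsto M_m([q])$. We therefore have morphisms of graded simplicial monoids
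$$V\longrightarrow\overline Z\longleftarrow W .$$
All the terms of these monoids are connected, since every vertex $E$ receives an edge from $\varnothing$.

**Lemma 3.10.** *Let $E$ and $F$ be finite sets of even and of odd integers respectively. The following canonical maps are weak equivalences:*

*(a) $A_\infty(E)\to\mathrm{Path}_{V_\infty}(\varnothing,E)$, if $E\ne\varnothing$;*

*(b) $A_\infty(F\cup E)\to\mathrm{Path}_{\overline Z_\infty}(\varnothing,E)$, if $F\cup E\ne\varnothing$;*

*(c) $A_\infty(F)\to\mathrm{Path}_{W_\infty}(\varnothing,\varnothing)$, if $F\ne\varnothing$.*

*Proof.* Choose finite sets $E=y_0\subset y_1\subset\cdots$ exhausting the positive even integers. In $C_\infty$, composition with an arrow is a map $w_{L,\varnothing}$ or $w_{\varnothing,R}$. Hence (a) follows from (CS3) and Lemma 1.3.

By Lemma 3.6, $Z_\infty$ is a Segal category. Let $E_0\subset E_1\subset E_2$, and choose a non-empty finite set $F_2$ of odd integers. Consider the map
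$$A_\infty\big(F_2\cup(E_2\smallsetminus E_1)\big)\to Z_\infty(E_0,E_1,E_2)$$
which lies over $(\varnothing,F_2)\in P_\infty([2])$ and has constant first coordinate. Its face $d_2$ is constant at an arrow $E_0\to E_1$. Its faces $d_0$ and $d_1$ are weak equivalences, by Lemma 3.6 and (CS3). So composition with this arrow is a weak equivalence $Z_\infty(E_1,E_2)\to Z_\infty(E_0,E_2)$.

Since $Z_\infty(E_0,E_1)$ is connected, the same holds for every arrow $E_0\to E_1$. Composition on the other side is treated in the same way, with a family $(F_1,\varnothing)$. Lemmas 1.3 and 3.6 now give (b). The same argument, with all the even sets empty and a constant sequence $y_k$, gives (c). ∎

*Proof of Theorem 3.3.* By Lemma 3.10, the maps of connected spaces $V_\infty\to\overline Z_\infty\leftarrow W_\infty$ induce weak equivalences on a path space. They are therefore weak equivalences. For the same reason, and by (CS3), left multiplication by $u$ is a weak equivalence on each of the three spaces.

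Lemma 3.4 thus applies to $V$, $\overline Z$ and $W$. It shows that
$$H(V)\to H(\overline Z)\leftarrow H(W)$$
are weak equivalences. Proposition 3.8 concludes. ∎

## 4. The stability theorem

**4.1.** Let $X$ be a non-unital $n$-groupoid with $4\le n\le\omega$, and let $x$ be an object. Choose proper cells $f:x\to x$ and $e:f\Rightarrow f$. For $F\subset[m]$, put
$$e_F=e_1*_0\dots*_0e_m:f^m\Rightarrow f^m,\qquad e_i=\begin{cases}e&\text{if }i\in F,\\1_f&\text{otherwise.}\end{cases}$$
This cell is proper exactly when $F\ne\varnothing$. By the interchange law, $e_F*_1e_{F'}=e_{F\cup F'}$ for disjoint $F$ and $F'$.

A $3$-cell from $e_F$ to $e_F$ is *split* if it can be written $\gamma_1*_0\dots*_0\gamma_m$, where $\gamma_i$ is a $3$-cell from $e_i$ to $e_i$. For $i\notin F$, the cell $\gamma_i$ is necessarily an identity.

Let $K_m(F)$ be the full subcategory of $X(e_F,e_F)$ whose objects are the split $3$-cells. No condition is imposed on cells of higher dimension. It is a monoid under $*_2$, so $G_m(F)=NK_m(F)$ is a simplicial monoid. Set
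$$w_{L,R}(a)=e_L*_1a*_1e_R,\qquad a\boxtimes a'=a*_0a'.$$
By the interchange law, these operations preserve split cells, are homomorphisms, and satisfy (CS1).

**Lemma 4.2.** *This system satisfies (CS2).*

*Proof.* Let $F\cap F'=\varnothing$ and $D=L\sqcup F\sqcup R=L'\sqcup F'\sqcup R'$. Put $\tilde a=w_{L,R}(a)$ and $\tilde b=w_{L',R'}(b)$, where $a$ and $b$ are cells of $K_m(F)$ and $K_m(F')$.

Suppose first that $b$ is a $3$-cell. Then $\tilde b$ is a $*_2$-product of split cells over $e_D$, each of which is an identity outside a single column $i\in F'$. Such an $i$ belongs to $L$ or to $R$.

If $i\in L$, the factor has the form $\lambda*_1e_F*_1e_R$, where $\lambda$ is a $3$-cell over $e_L$. Its $*_2$-composites with $\tilde a$, in either order, are both equal to $\lambda*_1a*_1e_R$. The case $i\in R$ is symmetric. Thus $\tilde a$ and $\tilde b$ commute when $b$ is a $3$-cell, and likewise when $a$ is one.

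In general, write $s$ and $t$ for the $3$-dimensional source and target. The interchange of $*_2$ and $*_3$ gives
$$\tilde a*_2\tilde b=(\tilde a*_2s\tilde b)*_3(t\tilde a*_2\tilde b)=(s\tilde b*_2\tilde a)*_3(\tilde b*_2t\tilde a)=\tilde b*_2\tilde a .$$
The two morphisms $K_m(F)\times K_m(F')\to K_m(D)$ therefore coincide. It remains to apply $N$. ∎

**Lemma 4.3.** *For $F\ne\varnothing$, the inclusion $A_m(F)\to NX^\circ(f^m,f^m)$ is a weak equivalence onto the component of $e_F$. The system satisfies (CS3).*

*Proof.* Write $K_m(F)=K^\circ\amalg\{1\}$. Being a full subcategory of the groupoid $X^\circ(e_F,e_F)$, the category $K^\circ$ is a groupoid.

Choose $i\in F$. Whiskering by powers of $f$, and then by $e_{F\smallsetminus\{i\}}$, gives a morphism $X^\circ(e,e)\to X^\circ(e_F,e_F)$. It is a Thomason equivalence by (G2) and Proposition 2.3, and it lands in $K^\circ$. Hence $K^\circ$ meets every component. By Proposition 2.3, $K^\circ\to X^\circ(e_F,e_F)$ is a Thomason equivalence.

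It follows that translation by an object of $K^\circ$, on either side, is a Thomason equivalence of $K^\circ$. So the subcategory of $X^\circ(f^m,f^m)$ with the single object $e_F$ and endomorphisms $K_m(F)$ is a groupoid. Its classifying space is $A_m(F)$. By Proposition 2.3, its inclusion induces a weak equivalence of loop spaces. This is the first assertion.

The maps in (CS3) are thereby identified with restrictions, to components, of whiskering maps between the spaces $NX^\circ(f^m,f^m)$. These are weak equivalences by (G2) and Proposition 2.3. ∎

**Theorem 4.4 (Stability theorem).** *Let $X$ be an ordinary non-unital $n$-groupoid with $n\le\omega$, or a simplicial one with $n\ge4$. Then the $2$-connected cover of every component of $NX$ is an infinite loop space.*

*Proof.* If $X$ is ordinary and $n\le3$, this cover is an Eilenberg–Mac Lane space $K(\pi,3)$. Otherwise, consider the commuting system of 4.1. By Theorem 3.3, $H(V)$ is an infinite loop space. It is $2$-connected, because $H(V)$, $V_\infty$ and $A_\infty(E)$ are connected. We identify it with the required cover.

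By interchange, $w_{\varnothing,F'}(a)*_2w_{F,\varnothing}(b)=a*_1b$. So composition in $C_m$ is induced by $*_1$. Sending every object of $C_m$ to $f^{2m}$, and using the inclusions on spaces of arrows, we obtain maps $V_m\to NX(x,x)$. They carry $\boxtimes$ to $*_0$, and so define a map
$$\rho:H(V)\to NX .$$

By the naturality of Lemma 1.3, $\Omega\rho$ is identified with
$$V_\infty\to\operatorname{colim}_mNX(x,x),$$
where the colimit is taken along whiskering by $f^2$. Let $E\neq\varnothing$. By Theorem 3.3 and Proposition 2.3, the map induced on paths from $\varnothing$ to $E$ is identified with
$$A_\infty(E)\to\operatorname{colim}_mNX^\circ(f^{2m},f^{2m}).$$
By Lemma 4.3, this is a weak equivalence onto a component. Hence $\rho$ induces an isomorphism on $\pi_k$ for all $k\ge3$. ∎

**Scholium 4.5.** The composition $*_3$ enters twice. It propagates commutation from split $3$-cells to all higher cells in Lemma 4.2. It also makes the restriction to split cells a passage to a full subcategory, which is harmless by Lemma 4.3. The cells $e_F$ are formed by horizontal composition and whiskering. These operations are excluded from regular composition, so there is no conflict with [He2] or [CH].

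## 5. Permutative models of infinite loop spaces

Let $\mathcal E$ be the topological Barratt–Eccles operad. The spaces $\mathcal E(S)$, for $S$ a finite set, are contractible. The operad contains the associative operad, so every $\mathcal E$-space is a monoid. Grouplike $\mathcal E$-spaces model connective spectra [Ma]. In this section we turn the paths in such a space into the arrows of a simplicial *permutative* category, that is, a symmetric strict monoidal one.

**5.1.** By a *graph* we mean a finite directed graph without directed cycles, subject to the following conventions.

- An edge may have no source vertex, and is then an *input*. It may have no target vertex, and is then an *output*. It may be both.
- At each vertex, the incoming edges form a non-empty ordered set, and so do the outgoing edges.

Graphs are *rigid*: an automorphism fixing the inputs is the identity, because every edge and every vertex is reached from an input by a directed path. This is the rigidity exploited in [JK] and [He1].

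Let $\mathcal L$ be a set. Define an operad $\mathcal W$ whose colours are the pairs of non-empty words in $\mathcal L$. Its operations are the isomorphism classes of non-empty graphs with edges labelled in $\mathcal L$, with ordered inputs and outputs, and with numbered vertices. Composition is substitution of graphs into vertices. By rigidity, the symmetric groups act freely on the operations.

A $\mathcal W$-algebra gives a permutative category whose objects are the words in $\mathcal L$, the only arrow at the empty word being its identity (compare [JS]). Composition comes from grafting, the tensor product from disjoint union, and identities and symmetries from graphs without vertices.

**5.2.** Let $p$ be an operation of $\mathcal W$. Let $J_p$ be the $\mathcal E$-space freely generated by a point for each edge of $p$ and, for each vertex $v$, by a path from the product of the incoming edges of $v$ to the product of its outgoing edges. Let $J_p^0$ be the path component of the product of the inputs of $p$.

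**Lemma 5.3.** *The space $J_p^0$ is contractible and contains the product of the outputs of $p$.*

*Proof.* Filter $J_p$ by the number of interior points of generating paths that occur in an element. It is then built from blocks indexed by finite multisets $S$ of edges and vertices. If $S$ has no repetition and contains $r$ vertices, the block is $\mathcal E(S)\times[0,1]^r$, attached along the boundary of the cube. Its codimension-one faces are attached to the blocks obtained by replacing a vertex by its incoming edges or by its outgoing edges.

Call a function $t$ from the vertices of $p$ to $[0,1]$ a *state* if, for each edge $v\to v'$, either $t(v)=1$ or $t(v')=0$. The states form a union $T_p$ of faces of a cube. Attach to a state the set $S(t)$ consisting of:

- the vertices with $0<t(v)<1$;
- the edges whose source, if any, has $t=1$ and whose target, if any, has $t=0$.

This set depends only on the open face containing $t$. It also determines that face, since $t(v)=1$ exactly when a directed path leads from $v$ to another element of $S(t)$. The constant states $0$ and $1$ give the inputs and the outputs.

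The blocks indexed by the sets $S(t)$ are attached to one another as the faces of $T_p$ are. No other block is attached to them. Indeed, if $S(t)$ contains all the incoming edges of $v$, then $t(v)=0$, and increasing $t(v)$ gives a state. The same applies to outgoing edges.

The union of these blocks is therefore open and closed in $J_p$. Since the spaces $\mathcal E(S)$ are contractible, the gluing lemma shows that its projection to $T_p$ is a homotopy equivalence. Finally, $T_p$ is contractible: decrease the coordinates to $0$ one at a time, treating each vertex after all its successors. So this union is $J_p^0$. ∎

**Proposition 5.4.** *To a grouplike $\mathcal E$-space $A$ one can functorially associate a simplicial permutative category $\mathcal P(A)$ whose objects are the words in the points of $A$. Its full subcategory $\mathcal P^\circ(A)$ of non-empty words has the following properties.*

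*(a) Composition with any arrow, and tensoring with the identity of any word, induce weak equivalences on spaces of arrows.*

*(b) There is a natural zigzag of weak equivalences $N\mathcal P^\circ(A)\simeq A$. It takes the component of a word $a$ to that of its product $|a|$.*

*Proof.* Take for $\mathcal L$ the set of points of $A$. Let $\widetilde{\mathcal W}$ be the operad whose operations are pairs consisting of an operation $p$ of $\mathcal W$ and a path in $J_p^0$ from the product of the inputs to the product of the outputs.

Given such paths for graphs $q_v$ substituted at the vertices of $p$, the universal property of $J_p$ gives a map $J_p\to J_{p(q_v)}$. These maps define the composition of $\widetilde{\mathcal W}$. By Lemma 5.3, the projection $\widetilde{\mathcal W}\to\mathcal W$ is a weak equivalence.

The spaces $\Pi(a,b)=\mathrm{Path}_A(|a|,|b|)$ form a $\widetilde{\mathcal W}$-algebra, because a path in $A$ for each vertex of $p$ determines a map $J_p\to A$. The symmetric groups act freely on both operads. Hence, after passing to singular complexes, the monadic bar construction [Ma, §9] gives natural weak equivalences of $\widetilde{\mathcal W}$-algebras
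$$\Pi\longleftarrow B(\widetilde{\mathcal W},\widetilde{\mathcal W},\Pi)\longrightarrow B(\mathcal W,\widetilde{\mathcal W},\Pi).$$
Let $\mathcal P(A)$ be the permutative category given by the last term.

Under this zigzag, composition is homotopic to concatenation of paths. Tensoring with the identity of a word $c$ is homotopic to multiplication by $|c|$. Since $A$ is grouplike, this proves (a).

For (b), let $\mathcal A\subset\mathcal W$ consist of the graphs that represent a composite of $r\ge0$ arrows. Its algebras are categories. Let $\widetilde{\mathcal A}\subset\widetilde{\mathcal W}$ consist of such graphs together with a path in the arc $[0,r]\subset J_p^0$ formed by the $r$ generating paths. The projection $\widetilde{\mathcal A}\to\mathcal A$ is again a weak equivalence.

Let $\Lambda$ be the category whose arrows $a\to b$ are the Moore paths $\gamma:[0,\ell]\to A$ from $|a|$ to $|b|$. Consider the pairs $(\gamma,\varphi)$, where $\varphi:[0,1]\to[0,\ell]$ preserves end points. They form an $\widetilde{\mathcal A}$-algebra: concatenate the $\gamma$ and the $\varphi$, and precompose the latter with the given path $[0,1]\to[0,r]$.

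The maps $(\gamma,\varphi)\mapsto\gamma$ and $(\gamma,\varphi)\mapsto\gamma\circ\varphi$ are weak equivalences of $\widetilde{\mathcal A}$-algebras, to $\Lambda$ and to $\Pi$. Applying $B(\mathcal A,\widetilde{\mathcal A},-)$ gives a natural zigzag of weak equivalences of simplicial categories between $\mathcal P^\circ(A)$ and $\Lambda$. Finally, the usual evaluation map from the classifying space of $\Lambda$ to $A$ is a weak equivalence, by Lemma 1.3. ∎

## 6. The converse of the stability theorem

The construction below follows an idea of Joyal and Kock [JK]. The lower cells are rigid diagrams, and the top cells are pulled back from a monoidal category.

**6.1.** Let $Y$ be an ordinary non-unital $j$-category, $j\ge1$. A *system of occurrences* on $Y$, labelled in a set $\mathcal L$, consists of:

- a finite set $O(s)$ labelled in $\mathcal L$ for each $j$-cell $s$, which is empty exactly when $s$ is an identity;
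- label-preserving bijections $O(s)\amalg O(t)\cong O(s*_it)$ for $i<j$.

We require that the two sides of each unit, associativity and interchange law give the same bijection.

Let $\mathcal P$ be a permutative category, possibly simplicial, whose objects are the words in $\mathcal L$. By the symmetry, $\mathcal P(O,O')$ makes sense for finite labelled sets $O$ and $O'$. Let $\mathcal I$ be an *ideal*: a family of subobjects of the $\mathcal P(a,b)$, for non-empty $a$ and $b$, stable under composition and tensor product with arbitrary arrows.

We extend $Y$ to a non-unital $(j+1)$-category $Y[\mathcal I]$. For parallel proper $j$-cells $s$ and $t$, the proper cells from $s$ to $t$ form $\mathcal I(O(s),O(t))$. Identities are adjoined formally. The composition $*_j$ is composition in $\mathcal P$, and $*_i$ for $i<j$ is the tensor product. When a formal identity $1_s$ is composed with a proper cell, it acts as the identity of $O(s)$ in $\mathcal P$.

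The laws involving only the $*_i$ with $i<j$ hold by the condition on occurrences and the coherence of the symmetry. Those involving $*_j$ hold because $\mathcal P$ is a category and its tensor product is a functor.

**6.2.** Let $Y_1$ be the free monoid on one generator, viewed as a category with one object, with $O(m)=[m]$. Given $Y_j$, put $Y_{j+1}=Y_j[\mathcal I]$, where $\mathcal P$ is the permutative category of isomorphism classes of graphs and $\mathcal I$ consists of the graphs with at least one vertex.

By rigidity, the set of vertices of a $(j+1)$-cell is defined up to a unique bijection. These sets therefore form a system of occurrences on $Y_{j+1}$, and the induction continues. Any two parallel proper $j$-cells of $Y_{j+1}$ are joined by a proper cell, given by a graph with one vertex.

Fix $k\ge2$ and a grouplike $\mathcal E$-space $A$. Define $Y_k^A$ from $Y_{k-1}$ in the same way, but using graphs whose vertices are labelled by points of $A$. Its occurrences are labelled in $A$. So we can form the simplicial non-unital $(k+1)$-category
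$$X_k(A)=Y_k^A[\mathcal P^\circ(A)].$$
It depends functorially on $A$.

**Proposition 6.3.** *The category $X_k(A)$ is a simplicial non-unital $(k+1)$-groupoid, and $NX_k(A)$ is weakly equivalent to the $k$-fold connective delooping of $A$.*

*Proof.* We show, by descending induction on $j$, that the proper homs of depth $j$ are groupoids, and that whiskering by proper cells of dimension $\le j$ induces Thomason equivalences between them.

For $j=k+1$, these homs are spaces of arrows of $\mathcal P^\circ(A)$. Whiskering is composition with an arrow, tensoring with an identity, or an isomorphism. Proposition 5.4(a) applies.

For $j=k$, let $u,v$ be parallel proper $(k-1)$-cells. The previous step shows that $X_k(A)^\circ(u,v)$ is a groupoid. Choose an order on the vertices of each unlabelled graph. This gives a functor
$$X_k(A)^\circ(u,v)\to\mathcal P^\circ(A),$$
natural in $A$. It is an isomorphism on spaces of proper arrows, and it meets every component. By Lemma 1.3 and Proposition 5.4(b),
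$$N\big(X_k(A)^\circ(u,v)\big)\simeq A\quad\text{naturally in }A.\tag{6.3.1}$$
On $\pi_0$, whiskering is a translation of the group $\pi_0A$. It is therefore a Thomason equivalence, by Proposition 2.3.

For $j<k$, the proper homs of depth $j$ are groupoids by induction, and they are connected by 6.2. Proposition 2.3 applies again. So $X_k(A)$ is a groupoid.

It remains to identify the deloopings. Choose proper cells $u_0,\dots,u_{k-1}$ of $Y_{k-1}$, with $u_0$ the object and $u_{j+1}$ an endomorphism of $u_j$. They determine a proper hom of $X_k(A)$ of each depth $j\le k$. Let $\Phi_j(A)$ be its classifying space. For $j<k$, this space is connected and $\Omega\Phi_j(A)\simeq\Phi_{j+1}(A)$ naturally. Moreover $\Phi_k(A)\simeq A$ by (6.3.1).

Thus every $\Phi_j$ preserves weak equivalences, and preserves finite products up to weak equivalence. It defines a product-preserving functor from the $\infty$-category $\mathrm{Sp}_{\ge0}$ of connective spectra to that of spaces.

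For an additive $\infty$-category $\mathcal C$, composition with $\Omega^\infty$ is an equivalence from product-preserving functors $\mathcal C\to\mathrm{Sp}_{\ge0}$ to product-preserving functors from $\mathcal C$ to spaces [GGN, §2]. So the $\Phi_j$ lift to functors $\widetilde\Phi_j$ with values in $\mathrm{Sp}_{\ge0}$, and $\widetilde\Phi_k\simeq\mathrm{id}$. For $j<k$ we have $\pi_0\widetilde\Phi_j=0$, and hence $\Omega\widetilde\Phi_j\simeq\widetilde\Phi_{j+1}$. It follows that $\widetilde\Phi_0\simeq\Sigma^k$. ∎

**Theorem 6.4.** *A $2$-connected space is weakly equivalent to the classifying space of a simplicial non-unital $4$-groupoid if and only if it is an infinite loop space.*

*Proof.* Necessity is Theorem 4.4. A $2$-connected infinite loop space is the threefold connective delooping of a grouplike $\mathcal E$-space $A$, and Proposition 6.3 applies with $k=3$. ∎

**Corollary 6.5.** *Let $k\ge2$. Every infinite loop space whose homotopy is concentrated in degrees $k$, $k+1$ and $k+2$ is weakly equivalent to the classifying space of an ordinary non-unital $(k+2)$-groupoid.*

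*Proof.* The corresponding $A$ is a $2$-type, so the spaces $Q$ of proper $(k+1)$-cells of $X_k(A)$ are $1$-types. Replace each $Q$ by its fundamental groupoid $\Pi_1Q$. This is compatible with all compositions, because $\Pi_1$ preserves products.

Declare all arrows of these groupoids to be proper $(k+2)$-cells. Then adjoin new identities, which act as the old ones when composed with proper cells. This gives an ordinary non-unital $(k+2)$-category, whose proper homs of depth $k+1$ we write $(\Pi_1Q)^+$.

The maps $Q\to N\Pi_1Q\leftarrow N(\Pi_1Q)^+$ are weak equivalences compatible with all compositions. They therefore induce weak equivalences on the classifying spaces of all proper homs of smaller depth. So the new category is a groupoid with the same homotopy type. ∎

## 7. Realizable homotopy types

Recall that a space is *realizable* if it is weakly equivalent to the classifying space of an ordinary non-unital $n$-groupoid, for some $n\le\omega$.

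**Theorem 7.1.** *Let $T$ be a connected finite-dimensional CW complex whose groups $\pi_kT$, $k\ge2$, are finitely generated. Then $T$ is realizable if and only if it is aspherical. In particular, a connected finite complex with finite fundamental group is realizable if and only if it is contractible.*

*Proof.* Aspherical spaces are realizable by Example 2.5. Conversely, suppose that $T$ is realizable, and let $\widetilde T$ be its universal cover. Let $Y$ be the universal cover of $\Omega\widetilde T$. It is the loop space of the $2$-connected cover of $T$. By Theorem 4.4, it is a simply connected infinite loop space.

Let $p$ be a prime. By Miller's theorem [Mi], the space of pointed maps from $B\mathbb Z/p$ to a finite-dimensional complex is weakly contractible. This property passes to loop spaces and to connected coverings. Hence $Y$ is equivalent to its $B\mathbb Z/p$-nullification.

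McGibbon [Mc] proved that, for a connected infinite loop space with torsion fundamental group, the $p$-completion of this nullification is contractible. So all $p$-completions of $Y$ are contractible. Since $Y$ is simply connected of finite type, it is weakly contractible.

Thus $\widetilde T$ is a $K(\pi,2)$ with $\pi$ finitely generated. As $\widetilde T$ is finite-dimensional, $\pi=0$.

For the last assertion, the homotopy groups are finitely generated by Serre's theorem, and a non-trivial finite group has no finite-dimensional classifying space. ∎

**Theorem 7.2.**

*(a) A $2$-connected rational space is realizable if and only if it is weakly equivalent to a product of Eilenberg–Mac Lane spaces.*

*(b) Let $k\ge3$. A space whose homotopy is concentrated in degrees $k$, $k+1$ and $k+2$ is realizable if and only if it is an infinite loop space.*

*Proof.* A connected rational infinite loop space is a product of Eilenberg–Mac Lane spaces. So (a) follows from Theorem 4.4 and Example 2.5. Assertion (b) follows from Theorem 4.4 and Corollary 6.5. ∎

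**Example 7.3.** Weak units do give more than strict ones, in every degree of connectivity. By Corollary 6.5, the homotopy fibre of
$$\mathrm{Sq}^2:K(\mathbb Z,k)\to K(\mathbb Z/2,k+2)$$
is realizable for all $k\ge2$. It is not a product of Eilenberg–Mac Lane spaces.

On the other hand, the obstruction appears in low dimensions. The $5$-type of $S^3\vee S^3$ is not realizable, since it is not an H-space.

The $6$-type of $S^3$ is not realizable either, although it is a loop space. If it were an infinite loop space, it would carry a homotopy commutative multiplication. Since $S^3\times S^3$ has dimension $6$, this multiplication would lift to a homotopy commutative multiplication on $S^3$, and none exists [Ja]. By passing to the $2$-connected cover, we see that the $6$-type of $S^2$ is not realizable.

**Scholium 7.4.** The construction of Section 6 makes one level of paths strict above the labelled cells. It rests on the contractibility proved in Lemma 5.3, for which we have no analogue at the next level. In particular, we do not know whether $\Omega^\infty\Sigma^\infty S^3$ is realizable. By Theorem 6.4, any further obstruction for $2$-connected spaces must use the strictness of a fifth composition.
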